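\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{theorem}{Theorem}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\hfill$\Box$\par\medskip}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\Vt}{\widetilde{\mathcal V}}
\newcommand{\A}{\mathcal A}
\newcommand{\Ab}{\bar{\mathcal A}}
\newcommand{\Ah}{\widehat{\mathcal A}}
\newcommand{\E}{\mathcal E}
\newcommand{\Th}{\widehat{\mathcal T}}
\newcommand{\I}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{\bf Universal Vassiliev invariants of links and virtually free fundamental groups}
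\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed oriented $3$-manifold has a group-like universal Vassiliev invariant of links if and only if its fundamental group is virtually free. For every compact oriented $3$-manifold with virtually free fundamental group we construct such an invariant, and we present the graded space of the Vassiliev filtration by labeled chord diagrams and explicit relations. For finite fundamental groups, and so for $P^3$, the usual relations suffice. For the other closed manifolds the obstruction comes from triple linking numbers in the universal covering.
\end{abstract}

\section*{Introduction}

The Kontsevich integral identifies the algebra of Vassiliev invariants of links in $\R^3$ with the graded dual of the coalgebra of chord diagrams. Andersen, Mattes and Reshetikhin extended it to cylinders over oriented surfaces with boundary (\cite{AMR}). Lieberum (\cite{Lie}) formulated the problem for any $3$-manifold $M$ in terms of chord diagrams labeled by $\pi_1(M)$. He solved it for cylinders over all surfaces with boundary, for $P^2\times I$, and for the two $S^2$-bundles over $S^1$. He left open the case of a general closed oriented manifold, and in particular that of $P^3$. Habiro and Massuyeau later made the invariant for handlebodies functorial under embeddings (\cite{HM}). Cylinders over closed surfaces are the subject of the preprint \cite{AM} and of Problem~3.23 of \cite{Oht}. Obstructions to integrating weight systems in more general manifolds were studied in \cite{Lin}, \cite{Kal} and \cite{Vas}. We know of no closed oriented manifold other than $S^3$ and $S^1\times S^2$ for which the existence of a universal invariant has been decided.

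In this paper we decide it for all closed oriented $3$-manifolds. As in \cite{Lie}, a universal invariant has to take group-like values. For a compact oriented $M$ we prove the following.

\begin{itemize}
\item If $\pi_1(M)$ is virtually free, then a universal Vassiliev invariant exists. Its target is the space of labeled chord diagrams modulo relations attached to the spheres of a prime decomposition. This covers $P^3$, lens spaces, all other spherical space forms, and their connected sums with each other, with handlebodies and with copies of $S^1\times S^2$.
\item If $M$ has a closed aspherical summand, then no universal Vassiliev invariant exists, whatever relations are imposed on the diagrams. The same holds for many manifolds with boundary.
\end{itemize}

For the first result we start by constructing the inverse of the invariant, from a rational section of a presentation of $\pi_1(M)$. For the second we show that a universal invariant would give an additive linking number of paths with any essential knot, which contradicts Poincar\'e duality. This differs from the theorem of Bellingeri and Funar (\cite{BF}), which concerns multiplicativity under composition of surface braids. We assume no compatibility with any composition.

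Section~\ref{s:def} contains the definitions and Section~\ref{s:main} the statements. Sections~\ref{s:hb} to~\ref{s:ZM} give the construction. Sections~\ref{s:marked} to~\ref{s:triple}, which are independent of it, give the obstruction.

\section{Links and labeled chord diagrams}\label{s:def}

Vector spaces are over $\Q$. The $3$-manifold $M$ is compact, connected and oriented, and $\pi=\pi_1(M)$. Filling a boundary sphere with a ball changes neither $\pi$ nor the set of links, so we assume that $\partial M$ contains no sphere.

Let $\LL(M)$ have as a basis the isotopy classes of oriented links. Let $\LL_n(M)$ be spanned by the desingularizations $[L]$ of singular links with $n$ double points. The map $L\mapsto L\otimes L$ induces a comultiplication $\Delta$ on the associated graded space $\gr\L(M)$. The linear forms vanishing on $\LL_{n+1}(M)$ form the space $\V_n$ of Vassiliev invariants of degree at most $n$, and $\V=\V(M)=\bigcup_n\V_n$ is a filtered algebra.

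\begin{defi}\label{d:univ}
A {\em universal Vassiliev invariant} of links in $M$ is a linear map $Z:\LL(M)\to\prod_n\LL_n(M)/\LL_{n+1}(M)$ such that
\begin{align}
Z(y)&=(y\bmod\LL_{n+1}(M))+\mbox{terms of degree $>n$}&&\mbox{for $y\in\LL_n(M)$},\label{e:univ}\\
\Delta Z(L)&=Z(L)\widehat\otimes Z(L)&&\mbox{for every link $L$}.\label{e:gl}
\end{align}
\end{defi}

These are the two conditions of Lemma~6 of \cite{Lie}. The first can always be met by choosing complements. Together they imply that $w\mapsto w\circ Z$ is an isomorphism of algebras from the graded dual of $\gr\LL(M)$ to $\V$.

Let $G$ be a group and $X$ a compact oriented $1$-manifold. A {\em $G$-labeled chord diagram} on $X$ is a chord diagram with finitely many further points of $X$ labeled by elements of $G$. Let $\A(G,X)$ be their span modulo the four-term relation (4T) and the following two relations.
\begin{itemize}
\item[(Rep)] Adjacent labels may be multiplied, and a label $1$ may be omitted.
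\item[(Nat)] If the same label stands directly before both ends of a chord, it may be moved behind both ends.
\end{itemize}
Let $\Ab(G,X)$ be the quotient in which diagrams with an isolated chord vanish, and let $\Ah(G,X)$ be its completion by degree. Write $\Ab(M)$ for the sum of the spaces $\Ab(\pi,X)$ over all closed $X$. Realizing chords by double points defines a surjective morphism of graded coalgebras
$$\psi:\Ab(M)\longrightarrow\gr\LL(M)$$
(\cite{Lie}, Proposition~3). The same construction applies to tangles.

\section{Main results: existence of universal invariants}\label{s:main}

Suppose that $\pi$ is virtually free. An irreducible summand of $M$ with infinite fundamental group is aspherical. Its group is torsion-free, hence free, so the summand is a handlebody. Therefore
$$M=M_1\#\cdots\#M_k,\qquad \pi=G_1*\cdots*G_k,$$
where $M_i$ is closed with finite group $G_i$, or a handlebody, or $S^1\times S^2$.

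Let $D$ be a diagram each of whose labels lies in one of the $G_i$, and let $c$ be a further point of its skeleton. For a labeled point $p$, let $D_p^-$ and $D_p^+$ be obtained by adding a chord from $c$ to a point just before, respectively just after, $p$. The {\em sphere relations} are
\begin{equation}\label{e:S}
\sum_{p\ \text{labeled in}\ G_i}(D_p^--D_p^+)=0\qquad(i=1,\dots,k),
\end{equation}
and, when $M_i=S^1\times S^2$, $G_i=\langle s\rangle$, and all labels from $G_i$ are $s^{\pm1}$,
\begin{equation}\label{e:S'}
\sum_{p\ \text{labeled}\ s}D_p^-\ -\sum_{p\ \text{labeled}\ s^{-1}}D_p^+=0.
\end{equation}
Let $\E(M)$ and $\E(X)$ be the quotients of $\Ab(M)$ and $\Ab(\pi,X)$ by these relations. If $k=1$ and $X$ is closed, then (\ref{e:S}) follows from (4T) by Lemma~7 of \cite{Lie}. For $M=S^1\times S^2$, relation (\ref{e:S'}) is the $S^2$-slide relation of \cite{Lie}.

\begin{theorem}\label{t:yes}
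Let $\pi$ be virtually free. Then $\psi$ induces an isomorphism of coalgebras $\E(M)\to\gr\LL(M)$, and $M$ has a universal Vassiliev invariant $Z_M$. Hence $\V(M)\cong\E(M)^*$ as algebras. If $\pi$ is finite, then $\E(M)=\Ab(M)$.
\end{theorem}

\begin{theorem}\label{t:no}
Let $M=M_1\#M_2$ with $M_1$ aspherical. Suppose that there is an element $\gamma_0\ne1$ of $\pi_1(M_1)$ no positive power of which is freely homotopic in $M_1$ to a loop in $\partial M_1$. Then $M$ has no universal Vassiliev invariant.
\end{theorem}

The hypothesis on $\gamma_0$ is automatic if $M_1$ is closed. It also holds if the interior of $M_1$ is hyperbolic of finite volume.

\begin{theorem}\label{t:iff}
A closed connected oriented $3$-manifold has a universal Vassiliev invariant if and only if its fundamental group is virtually free.
\end{theorem}
\begin{pf}
If some prime summand is aspherical, then the group is not virtually free and Theorem~\ref{t:no} applies. Otherwise the group is a free product of finite groups and copies of $\Z$. It is then virtually free, and Theorem~\ref{t:yes} applies.
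\end{pf}

We do not treat non-orientable manifolds. Some manifolds with boundary, such as cylinders over closed surfaces of positive genus, are covered by neither Theorem~\ref{t:yes} nor Theorem~\ref{t:no}. Also, Theorem~\ref{t:no} does not determine the kernel of $\psi$.

\section{Tangles in handlebodies}\label{s:hb}

Let $V=V_g$ be a cube with $g$ handles on top, with a fixed parenthesization $w$ of the handles. Let $F=\pi_1(V)$, with basis $x_1,\dots,x_g$. Tangles end on the bottom square, and their boundary words are parenthesized. For a manifold $N$ with such a square in its boundary, $\Th(N,X)$ is the span of the unframed tangles with skeleton $X$ and given boundary word, completed along the Vassiliev filtration.

An {\em embedding} $V\to N$ is standard near the bottom square and is taken up to isotopy. It is determined by the framed tangle formed by the cores of the handles. The span of the embeddings is filtered by crossing changes and framing changes of the cores. Filtrations add when embeddings are composed or applied to tangles.

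Let $Z$ be the Kontsevich functor for tangles in a cube, framed or unframed. We use an even rational associator and give maxima and minima the same normalization, as in \cite{LM} and \cite{Lie}. A tangle $T\subset V$ can be put in {\em standard position}, where it consists of parallel strands through the handles on top of a tangle $T_0$ in the cube. Parenthesize the upper boundary of $T_0$ as $w(u_1u_1^*,\dots,u_gu_g^*)$, where $u^*$ is $u$ read backwards with opposite signs. Define $Z_V(T)$ by closing the top of $Z(T_0)$ with arcs labeled $x_l^{\pm1}$. For an embedding $e$, let $Z_V(e)$ be the value on its framed cores.

\begin{fact}\label{f:Z}
{\rm(\cite{AMR}; \cite{Lie}, Theorems 1 and 17; \cite{HM}, Theorems 1.2 and 1.3.)} The map $Z_V$ is an isotopy invariant with group-like values, and it respects the decomposition by homotopy classes. It is a filtered isomorphism $\Th(V,X)\to\Ah(F,X)$ whose associated graded map is inverse to $\psi$. Likewise it identifies the completed span of the embeddings $V_{g'}\to V$ with the completion of $\A(F,X)$, where $X$ consists of $g'$ arcs.
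\end{fact}

The conventions of these papers differ by changes of parentheses and by central factors with constant term $1$. This does not affect the statement.

Let $\xi$ be a series in $\A(G,X)$, where $X$ consists of $g$ arcs. It defines a substitution map $\xi_*$ from $F$-labeled to $G$-labeled diagrams (\cite{HM}). Write all labels as $x_l^{\pm1}$. Replace the points labeled $x_l^{\pm1}$ by parallel copies of the $l$-th arc of $\xi$, reversed when the exponent is $-1$. Each chord endpoint of $\xi$ becomes the signed sum over the copies. For a tangle $T'$ in a cube and an embedding $e:V'\to V$ we have
\begin{align}
Z_V(T\circ T')&=Z_V(T)\circ Z(T')&&(T\subset V),\label{e:comp}\\
Z_V(e(T))&=Z_V(e)_*Z_{V'}(T)&&(T\subset V').\label{e:cable}
\end{align}
The first formula is immediate. For the second, note that $e(T)$ is a cable of the cores of $e$ placed on top of $T_0$. For an even associator, $Z$ commutes with doubling components (\cite{LM}, Theorem~4.2), as well as with reversing and deleting them. Both formulas hold for framed and for unframed $T$. Finally, the value on a juxtaposition of embeddings is the juxtaposition of the values, provided the handles of each factor form a parenthesized subword.

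\section{The map $\Psi$}\label{s:Psi}

Let $M$ be as in Theorem~\ref{t:yes}. Let $N_i$ be $M_i$ minus an open ball, with a square chosen in the new boundary sphere. Write $N_i$ as a cube with handles $H_i$, having this square as its bottom, with $2$-handles attached. If $G_i$ is infinite we use a single $2$-handle, so that $F_i=\pi_1(H_i)$ equals $G_i$. For a handlebody it is attached along a circle around the bottom square. For $S^1\times S^2$ it is attached along a meridian of the only $1$-handle.

Glue the $N_i$ side by side onto the top of a cube. The result $N$ is $M$ minus a ball. The cube and the $H_i$ form a cube with handles $H$. We parenthesize its handles so that those of each $H_i$ form a subword. Let $j:H\to N$ be the inclusion and
$$\rho:F=F_1*\cdots*F_k\longrightarrow\pi$$
the induced map. By general position every singular tangle in $N$ can be moved into $H$. Isotopy in $N$ is generated by isotopy in $H$ and slides of a strand over a $2$-handle.

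We allow labels in $\Q F$ by multilinearity. Let $J^m$ be spanned by the diagrams with at least $m$ labels of the form $r-1$, $r\in\ker\rho$.

\begin{lemma}\label{l:cont}
The map $jZ_H^{-1}$ sends an element of $J^m$ of degree $n$ to an element of filtration at least $n+m/2$. This holds for tangles and for embeddings, and also for $(H_i,N_i)$ in place of $(H,N)$.
\end{lemma}
\begin{pf}
Consider a diagram with labels $r_1-1,\dots,r_m-1$. Let $V$ be $H$ with $m$ extra handles $y_1,\dots,y_m$, and let $D$ be obtained by writing $y_l$ in place of $r_l-1$. The given diagram is $\eta_*\prod_l(1-q_{l*})D$. Here $\eta$ and $q_l$ are the chordless diagrams of the substitutions $y_l\mapsto r_l$ (for all $l$) and $y_l\mapsto1$ (for one $l$).

Let $p_l:V\to V$ be the embedding that replaces the $l$-th extra core by a trivial arc in the cube. Then $Z_V(p_l)$ is $q_l$ with the value of a maximum inserted on that arc. Hence $q_l=Z_V(p_lk_l)$, where $k_l$ is a series of embeddings that tie local framed knots in this handle, and $1-k_l$ has filtration at least $1$. Operations with different $l$ commute. By (\ref{e:cable}), the element to be estimated is
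$$\Bigl(j\,Z_H^{-1}(\eta)\prod_l(1-p_lk_l)\Bigr)\bigl(Z_V^{-1}D\bigr).$$
Now $jZ_H^{-1}(\eta)$ is a series of embeddings $e:V\to N$ whose extra cores are null-homotopic. So it suffices to show that $e\prod_l(1-p_lk_l)$ has filtration at least $m/2$ for each such $e$.

The extra cores of $e$, closed by segments in the bottom square, bound discs that meet themselves and each other only in disjoint clasps and meet the other cores transversally. To find such discs, obtain these cores from trivial arcs by finger moves, and cut each ribbon singularity into two clasps. Each clasp, and each intersection with another core, can be removed by one crossing change. These changes have disjoint supports and do not affect the remaining singularities. Add framing changes that make the framings of the discs' boundaries trivial. Then
$$e=\sum_Ye_Y,$$
where $Y$ runs over the subsets of this set of changes, and $e_Y$ is the alternating sum over the changes in $Y$, all changes outside $Y$ having been performed.

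The term $e_Y$ has filtration at least $|Y|$. If no change in $Y$ involves the $l$-th extra core, then that core is trivial in every term of $e_Y$, so $e_Yp_l=e_Y$. The factor $1-p_lk_l$ can then be replaced by $1-k_l$. This applies to at least $m-2|Y|$ indices, and $|Y|+\max(0,m-2|Y|)\ge m/2$.
\end{pf}

Complete $\Q F_i$ by the powers of the kernel of $\Q F_i\to\Q G_i$. The group-like elements of the completion include $F_i$ and the Malcev completion $\widehat R$ of $R=\ker(F_i\to G_i)$ (\cite{Qui}, Appendix~A). The group $F_i\widehat R$ is an extension of $G_i$ by $\widehat R$, and this extension splits. Indeed, if $G_i$ is infinite then $R=1$. If $G_i$ is finite, the successive obstructions lie in $H^2(G_i;W)=0$, where $W$ runs over the lower central quotients of $\widehat R$, which are $\Q$-vector spaces.

Choose splittings and let $\sigma$ be their free product. Let $\sigma_*$ replace each label $g\in\pi$ by $\sigma(g)$. It takes values in the completion of the $F$-labeled diagrams by degree and by the $J^m$. It respects (Rep) because $\sigma$ is multiplicative. It respects (Nat) and $\Delta$, and satisfies $\sigma_*(\xi_*D)=(\sigma_*\xi)_*D$, because each $\sigma(g)$ is group-like. By Lemma~\ref{l:cont} we can define
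$$\Psi=j\,Z_H^{-1}\sigma_*:\Ah(\pi,X)\longrightarrow\Th(N,X).$$

\begin{lemma}\label{l:Psi}
(1) $\Psi$ is a filtered morphism of coalgebras with associated graded map $\psi$.

(2) There are series $\xi_i$ of $G_i$-labeled diagrams on the cores of $H_i$ whose juxtaposition $\xi$ satisfies $\Psi\xi_*=jZ_H^{-1}$. The part of $\xi$ of degree $0$ induces $\rho$, and $\xi_i$ has no chords if $G_i$ is infinite.
\end{lemma}
\begin{pf}
(1) The three maps composing $\Psi$ respect $\Delta$. Modulo $J^1$, the element $\sigma_*D$ is obtained from $D$ by lifting the labels to $F$. So the claim follows from Fact~\ref{f:Z} and Lemma~\ref{l:cont}.

(2) The same formula defines a map $\Psi_i$ from series of $G_i$-labeled diagrams on the cores of $H_i$ to the completed span of the embeddings $H_i\to N_i$. Singular embeddings can be moved into $H_i$. As in (1), it follows that $\Psi_i$ is surjective on the associated graded spaces, and hence surjective. Choose $\xi_i$ so that $\Psi_i(\xi_i)$ is the inclusion. Its part of degree $0$ is the homotopy class of the inclusion. If $F_i=G_i$, this part alone is a solution. Now $jZ_H^{-1}(\sigma_*\xi)=j$, and (\ref{e:cable}) gives
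$$\Psi(\xi_*D)=jZ_H^{-1}\bigl((\sigma_*\xi)_*D\bigr)=\bigl(jZ_H^{-1}(\sigma_*\xi)\bigr)(Z_H^{-1}D)=jZ_H^{-1}D.$$
\end{pf}

\section{The invariant $Z_M$}\label{s:ZM}

Let $\Sigma_i\subset N_i$ be a sphere parallel to the new boundary sphere. If $M_i=S^1\times S^2$, let $\Sigma_i'$ be the sphere formed by a meridian disc of $H_i$ and the core of the $2$-handle. These spheres cut $N$ into punctured irreducible manifolds, and they generate $\pi_2(N)$ as a $\pi$-module.

Let $\Sigma$ be one of them. A tangle $T$ in standard position crosses $\Sigma$ in a bundle $b$ of strands, which corresponds to a parenthesized subword of the upper boundary of $T_0$. Suppose that $T_0$ has a maximum at the very top, next to $b$. Let $T^\Sigma$ be obtained by winding one of the two strands of this maximum once around $b$. Sweeping that strand over the rest of $\Sigma$ shows that $T$ and $T^\Sigma$ are isotopic in $N$.

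Define the sphere relations for $F=F_1*\cdots*F_k$ by (\ref{e:S}) and (\ref{e:S'}).

\begin{lemma}\label{l:sphere}
(1) The elements $Z_H(T^\Sigma)-Z_H(T)$ and the sphere relations span the same closed subspace of $\Ah(F,X)$.

(2) $\Psi$ vanishes on the sphere relations for $\pi$, and $\xi_*$ maps sphere relations for $F$ to series of sphere relations for $\pi$.
\end{lemma}
\begin{pf}
(1) Let $t$ be the signed sum of the chords from the winding strand to the strands of $b$. The difference is obtained from $Z_H(T)$ by inserting $\Phi^{-1}(e^{\pm t}-1)\Phi$ below the maximum. Here $\Phi$ is the associator of $b$ and the two strands of the maximum. So every term contains a chord with one end summed over $b$. The uppermost such end is adjacent to the labels, and therefore the term is a sphere relation. Conversely, draw a diagram $D$ with its labels on the handles and with $c$ at a maximum next to $b$. Take for $T$ a singular tangle realizing it. The corresponding relation is then, up to sign, the lowest term of the difference. Successive approximation proves (1).

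(2) The map $\sigma_*$ respects the free factors and is the identity on the infinite ones. So it sends sphere relations to limits of sphere relations, and these are killed by $jZ_H^{-1}$ by (1). The map $\xi_*$ preserves (\ref{e:S'}) because the relevant $\xi_i$ has no chords. It turns (\ref{e:S}) into a sum over the inserted copies of the arcs of $\xi_i$, in which the chord from $c$ ends at the start of a copy with sign $+$ and at its end with sign $-$. Expand this as a telescoping sum along the copies. The contributions of the chords of $\xi_i$ cancel by (4T). The contributions of the labels form relation (\ref{e:S}).
\end{pf}

\begin{pf}[Proof of Theorem~\ref{t:yes}]
For a tangle $T\subset H$, let $Z_M(T)$ be the image of $\xi_*Z_H(T)$ in the completion of $\E(X)$. By Lemmas~\ref{l:Psi} and~\ref{l:sphere}, the maps $\Psi$ and $\psi$ are defined on this quotient, and
\begin{equation}\label{e:ZM}
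\Psi Z_M=j,\qquad Z_M(T^\Sigma)=Z_M(T),\qquad Z_M(T\circ T')=Z_M(T)\circ Z(T').
\end{equation}
On a singular tangle realizing a diagram $D$, the lowest term of $Z_M$ is $D$.

We show by induction on $n$ that $\psi$ is injective on the part $\E_n(X)$ of degree $n$, for all $X$ without circles. For $n=0$ this is clear. Let $n\ge1$ and assume it in degrees less than $n$. By the first equation in (\ref{e:ZM}), the terms of $Z_M(T)$ of degree less than $n$ then depend only on the isotopy class of $T$ in $N$.

For a tangle $S\subset H$ with one double point and no circles, let $f(S)\in\E_n(X)$ be the term of degree $n$ of $Z_M([S])$. We claim that $f$ is unchanged by a slide over a $2$-handle. Pull the double point to the bottom along a path in $H$ that avoids the slide. The two singular tangles become $T_1\circ S'$ and $T_2\circ S'$. Here $S'$ is a singular tangle in a cube, and $T_1,T_2$ have no circles and are isotopic in $N$. Since $Z([S'])$ starts in degree $1$, the claim follows from (\ref{e:ZM}). Thus $f$ is an invariant of singular tangles in $N$.

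We integrate $f$ by the method of \cite{Lin}, \cite{Kal} and \cite{Vas}. Along a generic homotopy of tangles in $N$, add the values of $f$ at the crossing changes, with their signs. In a generic two-parameter family, the singularities of codimension two are pairs of double points and cusps. The sum vanishes on a small loop around either, because the loop can be moved into $H$, where $f$ is the jump of a function. Hence the sum defines a homomorphism on the fundamental group of each component of the space of maps $X\to N$ with fixed ends.

As $X$ consists of arcs, this group is a product of copies of $\pi_2(N)$. It is generated by loops that push a finger of an arc along a path to a sphere $\Sigma$ and sweep it over $\Sigma$. Such a loop is freely homotopic to an isotopy from some $T$ to $T^\Sigma$, followed by a homotopy within $H$ back to $T$. Its sum is zero by (\ref{e:ZM}). Therefore there is an invariant $\zeta$ of tangles in $N$ with $\zeta([S])=f(S)$. It vanishes on filtration $n+1$, and $\zeta\psi$ is the identity of $\E_n(X)$. This completes the induction.

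It follows that $Z_M$ is invariant under isotopy in $N$ for tangles without circles. Two links related by a slide can be written as $T_1\circ T'$ and $T_2\circ T'$, where $T'$ lies in a cube and $T_1,T_2$ have no circles and are related by a slide. So $Z_M$ is an invariant of links in $M$. Its lowest terms give a left inverse of the surjection $\psi:\E(M)\to\gr\LL(M)$, which is therefore bijective. In particular the sphere relations span a coideal. Finally $Z_M=\Psi^{-1}$, so $Z_M$ satisfies (\ref{e:univ}) and (\ref{e:gl}) by Lemma~\ref{l:Psi}.
\end{pf}

\section{Marked links}\label{s:marked}

From now on $M$ and $\gamma_0$ are as in Theorem~\ref{t:no}, and $G=\pi_1(M_1)\subset\pi$. We use the following consequences of geometrization, of the Seifert fiber space theorem, and of the work of Agol and Wise. See \cite{AFW}, and \cite{Ham} for part (1).

\begin{fact}\label{f:geom}
(1) Every cyclic subgroup of $\pi$, including the trivial one, is an intersection of subgroups of finite index.

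(2) The universal covering of the interior of a prime summand of $M$ is $S^3$, $S^2\times\R$ or $\R^3$. For $M_1$ it is $\R^3$.

(3) If $\pi$ has non-trivial center, then $M=M_1$, and each central element is represented by the orbits of a circle action on $M$, not necessarily effective.

(4) Since $M_1$ is not a ball or a solid torus, either $G$ has a subgroup of finite index with first Betti number at least $2$, or $M_1$ is a Sol manifold.
\end{fact}

Let $\wt M$ be the universal covering of the interior of $M$. It is a tree of punctured copies of the spaces in (2). One of these copies is the $\R^3$ covering $M_1$, with a free $G$-orbit of balls removed. Nesting the other copies inside these balls gives a $G$-equivariant embedding $\wt M\subset\R^3$, which we fix.

Call two non-trivial elements of $G$ {\em commensurable} if they have conjugate non-trivial powers. There are infinitely many commensurability classes. In the first case of (4), take the subgroup $G'$ to be normal. Then $G$ permutes the infinitely many lines of $H_1(G';\Q)$ with finite orbits. In the second case, $G$ preserves up to sign a binary quadratic form on a normal subgroup $\Z^2$, and the values of this form lie in infinitely many classes modulo rational squares. So we can choose $\gamma_1,\gamma_2,\gamma_3\in G$ such that $\gamma_0,\dots,\gamma_3$ are pairwise incommensurable.

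Choose a connected simple graph $Y$ without non-trivial automorphisms, with vertices $P_1,\dots,P_m$. Orient its edges and label them by elements of $\pi$, so that the labels on a maximal tree are $1$ and the other labels generate $\pi$. This is possible if $Y$ has enough cycles.

\begin{defi}
A {\em marked link} is a link with components named $K_0,\dots,K_3$, $O$, $P_1,\dots,P_m$, together with a component $\wt A$ of the preimage in $\wt M$ of each component $A$. We require that $O$ and the $P_j$ are null-homotopic, and that $\gamma_i$ generates the stabilizer of the line $\wt K_i$ and moves it forward.
\end{defi}

If a link has a marking, then the group
$$\prod_{i=0}^3C_\pi(\gamma_i)/\langle\gamma_i\rangle\ \times\ (\pi^{m+1}\rtimes\mathfrak S_{m+1})$$
acts simply transitively on its markings. Here $C_\pi$ denotes the centralizer. By Fact~\ref{f:geom}(3), the center of $\pi$, embedded diagonally, acts trivially on isotopy classes of marked links. Let $\Gamma$ be the quotient by this center.

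Let $\Vt=\bigcup_n\Vt_n$ be the algebra of Vassiliev invariants of marked links. Let $\I\subset\Vt$ be the ideal of all $a$ such that, for each marked link $y$, only finitely many $g\in\Gamma$ have $a(gy)\ne0$. For $a\in\I\cap\Vt_n$ put
$$\tr a=\sum_{g\in\Gamma}a\circ g\in\V_n,$$
with value $0$ on links that have no marking.

For a null-homotopic component $A$, another component $B$, and $g\in\pi$, let $\lk(\wt A,g\wt B)$ be the intersection number of $g\wt B$ with a singular disc in $\wt M$ bounded by $\wt A$. The embedding $\wt M\subset\R^3$ shows, after translation by $g^{-1}$, that the choice of the disc does not matter. We call these invariants of degree $1$ the {\em coordinates}. They are permuted by $\Gamma$, and almost all of them vanish on any given marked link.

Enlarge $Y$ by vertices $K_0,\dots,K_3$, and by an edge with label $1$ from $P_1$ to each $K_i$. The edges obtained so far are the {\em background edges}. Put $S_i=G/\langle\gamma_i\rangle$. We refer to $s\wt K_i$ as the line $s\in S_i$. Add a vertex $O$, edges from $O$ to $K_i$ with labels $s_i\in S_i$ for $i=1,2,3$, and an edge from $O$ to $P_1$ with any label. An edge $e$ from $A$ to $B$ with label $g$ determines the coordinate $\ell_e=\lk(\wt A,g\wt B)$. We write $\ell_i=\lk(\wt O,s_i\wt K_i)$.

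Take knots $K_i$ in the punctured $M_1$ and small trivial circles $O,P_j$, with lifts forming a marking. For each edge $e$ choose an arc from $\wt A$ to $g\wt B$, in general position. Push a finger of $A$ along the projection of this arc and wind it $x_e$ times around $B$. We call the resulting marked links $L(x)$ a {\em test family}. On $L(x)$ we have $\ell_e=x_e$, and all other coordinates vanish. We keep the $K_i$, the $P_j$ and the background arcs fixed, so that test families differ only in $O$ and its four arcs.

Increasing $x_e$ by $1$ is a crossing change. Hence, as for twist sequences (\cite{Tra}), an invariant of degree $n$ restricts to a polynomial in $x$ of degree at most $n$. The coefficient of a monomial of degree $n$ is, up to a product of factorials, the value on a singular link with $n$ double points. It therefore depends only on the labels of the edges occurring in the monomial, and not on the arcs.

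\begin{lemma}\label{l:b}
For distinct $i,j\in\{1,2,3\}$, let $b_{ij}$ be the product of $\ell_i$, $\ell_j$ and the coordinates of the background edges. Then $b_{ij}\in\I$, and $b_{ij}(gL(x))=0$ for all $g\ne1$ in $\Gamma$.
\end{lemma}
\begin{pf}
Suppose that $g$ fixes each factor of $b_{ij}$. Then it preserves the names of the components. The maximal tree shows that it moves all $\wt P_l$ by the same element of $\pi$, and the other edges of $Y$ show that this element is central. We may take it to be $1$. Then $g$ fixes the $\wt K_l$. It moves $\wt O$ by an element stabilizing the lines $s_i$ and $s_j$, and such an element is trivial. So $g=1$.

Thus $g$ is determined by its effect on the factors of $b_{ij}$. Only finitely many coordinates are non-zero on a marked link, so $b_{ij}\in\I$.

If $b_{ij}(gL(x))\ne0$, then $g$ maps the edges occurring in $b_{ij}$ to edges of the enlarged graph. It fixes the vertices $K_l$, hence the only neighbor $P_1$ of $K_0$, and hence the only other neighbor $O$ of $K_i$. So it induces an automorphism of $Y$, which is trivial. As the graph is simple, $g$ fixes each factor of $b_{ij}$.
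\end{pf}

\section{The derivation $E$}\label{s:E}

Assume that $M$ has a universal Vassiliev invariant $Z$. Define $E:\V\to\V$ by $E(w\circ Z)=n\,w\circ Z$ for every linear form $w$ on $\LL_n(M)/\LL_{n+1}(M)$. It has three properties.
\begin{itemize}
\item[(E1)] $E$ is a derivation.
\item[(E2)] $Ef-nf\in\V_{n-1}$ for $f\in\V_n$.
\item[(E3)] For each link $L$ and each $n$ there is a finite linear combination $L'$ of links with $(Ef)(L)=f(L')$ for all $f\in\V_n$.
\end{itemize}
The first follows from (\ref{e:gl}) and the second from (\ref{e:univ}). For the third, choose $L'$ with $Z_d(L')=d\,Z_d(L)$ in all degrees $d\le n$, which is possible by (\ref{e:univ}).

The next lemma lets us apply $E$ to invariants of marked links.

\begin{lemma}\label{l:lift}
Let $y=L(x)$, where the $x_e$ are distinct positive integers. If $a\in\I$ and $h\in\Vt$ both vanish on the orbit $\Gamma y$, then $E\tr(ah)$ vanishes at $y$.
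\end{lemma}
\begin{pf}
Let $\NN$ be the set of $h\in\Vt$ such that $(E\tr(ah))(y)=0$ for all $a\in\I$ that vanish on $\Gamma y$. It is a $\Gamma$-stable ideal. It contains every $f\in\V$ with $f(y)=0$, by (E1) and $\tr(af)=f\tr a$. By (E3) it is closed under limits of sequences of bounded degree that are eventually constant at each marked link.

Let $\pi'$ be a normal subgroup of finite index in $\pi$. Summing $\lk(\wt A,\cdot)$ over the $\pi'$-orbit of $g\wt B$ gives a {\em reduced coordinate}, again of degree $1$. There are finitely many of these, and $\Gamma$ acts on them through a finite permutation group $\bar\Gamma$. Let $\bar y$ be the vector of their values at $y$. Its non-zero entries are the $x_e$.

The stabilizer of $\bar y$ in $\bar\Gamma$ is trivial. Indeed, the $x_e$ are distinct, so an element of the stabilizer fixes every edge and hence every vertex. Modulo $\pi'$, the labels force it to move all chosen lifts by one central element of $\pi/\pi'$. It then fixes all reduced coordinates.

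The quotient map of an affine space by a finite group is unramified along a free orbit. So the ideal of $\bar\Gamma\bar y$ is generated by the invariant polynomials vanishing at $\bar y$. These define elements of $\V$. Hence $\NN$ contains every polynomial in the reduced coordinates that vanishes on $\bar\Gamma\bar y$.

Let $\chi=\prod_ep_e(\ell_e)$, where the polynomial $p_e$ takes the value $1$ at $x_e$ and vanishes at $0$ and at the other $x_{e'}$. Then $\chi$ is a multiple of $b_{12}$. By Lemma~\ref{l:b} we have $\chi\in\I$ and $(\tr\chi)(y)=1$. Let $\bar\chi$ be the same polynomial in the reduced coordinates. It vanishes on $\bar\Gamma\bar y\setminus\{\bar y\}$.

Let $\pi'$ run through a cofinal decreasing sequence. By Fact~\ref{f:geom}(1), $\bar\chi$ converges to $\chi$. A given $g\ne1$ in $\Gamma$ moves some coordinate, so by the same fact it is eventually non-trivial in $\bar\Gamma$. From then on $\bar\chi\cdot(\bar\chi\circ g)\in\NN$. Passing to the limit gives
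$$\chi\cdot(\chi\circ g)\in\NN\qquad(g\ne1).$$

Now compute modulo $\NN$. We have $\tr\chi\equiv1$, and so $\chi\equiv\chi\tr\chi\equiv\chi^2$. If $h$ vanishes on $\Gamma y$, then
$$\chi h\equiv\chi^2h\equiv\chi\tr(\chi h)\equiv0.$$
The same holds for every translate of $\chi$. Therefore $h\equiv h\tr\chi\equiv0$.
\end{pf}

For $y$ as in the lemma, choose $b\in\I$ with $b(y)\ne0$ and $b(gy)=0$ for $g\ne1$, for example $b=b_{ij}$. Put
\begin{equation}\label{e:partial}
\partial_yh=\frac{\bigl(E\tr(b^2(h-h(y)))\bigr)(y)}{b(y)^2}\qquad(h\in\Vt).
\end{equation}
This does not depend on $b$. To see this, scale two choices so that $b(y)=b'(y)=1$, and apply Lemma~\ref{l:lift} to $b-b'$ and $(b+b')(h-h(y))$. In particular $\partial$ is compatible with changes of marking. If $h(y)=h'(y)=0$, then Lemma~\ref{l:lift}, applied to $bh$ and $bh'$, gives $\partial_y(hh')=0$. So $\partial_y$ satisfies the Leibniz rule at $y$.

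We extend $\partial_y$ by the quotient rule to fractions $\phi$ whose denominator is a monomial in the $\ell_e$. By (\ref{e:partial}), $\partial_{L(x)}\phi$ is a Laurent polynomial in $x$. We denote it by $\partial\phi$, and its {\em constant term} by $\langle\phi\rangle$. Both depend on the test family.

\begin{lemma}\label{l:ct}
Let $i,j\in\{1,2,3\}$ be distinct. Let $u=1$ or $u=\ell_i\ell_j$, and let $d$ be its degree. Suppose that $h\in\Vt_{d+1}$ equals $\lambda u$ on the test family, with $\lambda\in\Q$. Then all terms of $\partial(h/u)$ have total degree at most $0$, and
$$\langle h/u\rangle=\lambda+c(h).$$
Here $c$ is a finite linear combination of evaluations at marked links, and it depends only on $u$, $s_i$ and $s_j$.
\end{lemma}
\begin{pf}
Let $b=b_{ij}$, and let $n$ be the degree of the monomial $b^2u$. By (E2),
$$f=(E-n-1)\tr(b^2h)\in\V_n,\qquad f'=(E-n)\tr(b^2u)\in\V_{n-1}.$$
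By Lemma~\ref{l:b}, on the test family we have
$$\partial(h/u)=\frac{E\tr(b^2h)-\lambda E\tr(b^2u)}{b^2u}=\lambda+\frac{f-\lambda f'}{b^2u}.$$
So all terms have degree at most $0$, and $\langle h/u\rangle-\lambda$ is the coefficient of the monomial $b^2u$ in $f(L(x))$. This coefficient has top degree. It can therefore be computed on one singular link, chosen in terms of $u$, $s_i$ and $s_j$ alone. By (E3), and since $b\in\I$, it is a fixed finite combination of values of $h$.
\end{pf}

\section{Triple linking numbers in the universal covering}\label{s:triple}

Fix $s_i\in S_i$ for $i=0,\dots,3$. Each marked link $y$ gives four proper lines and a circle $\wt O$ in $\R^3$. We call the lines of the test families the {\em reference lines}.

Choose $\gamma_i$-equivariant homotopies in $\R^3$ from the reference lines $\wt K_i$ to those of $y$, and translate them by $G$. The stabilizers of two of our four lines intersect trivially, so their tracks meet in a compact set. Damp the homotopies far out at both ends. This gives four disjoint lines that agree with those of $y$ on a large compact set and with the reference lines near infinity. We call them a {\em truncation} of $y$. The spaces of equivariant maps $\R\to\R^3$ are contractible. Hence any two sufficiently large truncations of isotopic marked links are related by a compactly supported homotopy during which the four lines and $\wt O$ stay mutually disjoint.

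Let $W$ have the basis $\varepsilon_0,\dots,\varepsilon_3$. Let $U=W\times\Lambda^2W$ be the group with product
$$(a,\alpha)(b,\beta)=(a+b,\ \alpha+\beta+\tfrac12a\wedge b).$$
A homomorphism from the fundamental group of the complement of the four lines to $U$ is {\em admissible} if it sends each meridian of the $i$-th line to an element $(\varepsilon_i,u\wedge\varepsilon_i)$ with $u\in W$.

Choose coordinates in which the lines project properly to the plane. For this, move them off the vertical axis and stretch the horizontal planes. The Wirtinger relations say that $u$, taken modulo $\varepsilon_i$, changes by $\pm\varepsilon_j$ when the $i$-th line passes under the $j$-th. So the values on one meridian of each line can be prescribed freely, and they determine an admissible homomorphism.

Fix an admissible homomorphism for the reference lines, and call it the {\em normalization}. For a truncation, take a ball containing all the modifications. Take meridians of the four negative ends that lie, with their tails and base point, outside this ball. Use the admissible homomorphism that agrees with the normalization on them. The tails do not matter, since a loop outside the ball has the same linking numbers with both systems of lines.

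Let $(\ell,\mu)$ be the image of $\wt O$, so that $\ell=\sum_i\ell_i\varepsilon_i$. Conjugation changes $\mu$ by $a\wedge\ell$, and self-crossings of a line or of $\wt O$ change nothing. Therefore
$$\nu=\ell\wedge\mu\in\Lambda^3W$$
is an invariant of marked links. The entries of $\mu$ are triple linking numbers in the sense of Milnor (\cite{Mil}). The idea of combining them with linking numbers to get invariants of finite type appears in \cite{MT}.

In a diagram, $\ell$ and $\mu$ are polynomials of degrees $1$ and $2$ in the variables that record which strand is on top at each crossing. So the components $\nu_{ijk}$ lie in $\Vt_3$. Each involves only the three lines named. The identity $\ell\wedge\nu=0$ reads
\begin{equation}\label{e:koszul}
\ell_3\nu_{012}+\ell_1\nu_{023}+\ell_2\nu_{031}=\ell_0\nu_{123}.
\end{equation}
A change of normalization adds $\sum_i\ell_i\,a_i\wedge\varepsilon_i$ to $\mu$, with constants $a_i\in W$. So it adds to $\nu_{0ij}$ a linear combination of $\ell_i\ell_j$, $\ell_0\ell_i$ and $\ell_0\ell_j$.

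Consider a test family with labels $s_1,s_2,s_3$, and write $x_i$ for the value of $\ell_i$. Then $\ell_0=0$. The image of $\wt O$ is the product of three elements $(\varepsilon_i,u_i\wedge\varepsilon_i)^{x_i}$, taken in the cyclic order of the fingers. The $u_i$ depend only on the arcs. Let $u_i^0$ be the $\varepsilon_0$-coordinate of $u_i$. Multiplying out gives
\begin{equation}\label{e:values}
\nu_{0ij}=(u_i^0-u_j^0)\,x_ix_j,\qquad
\nu_{123}=\pm\tfrac12x_1x_2x_3+\mbox{terms of degree $2$},
\end{equation}
where the sign is that of the cyclic order.

Let $\Omega$ be the complement in $\R^3$ of all reference lines of $S_0$. The $i$-th and $j$-th arcs form a path $\alpha_{ij}$ in $\Omega$ from the line $s_i$ to the line $s_j$. Up to homotopy in $\Omega$, every tripod joining three such lines comes from a test family. Define a function $\Lambda_{ij}:S_0\to\Q$ by
$$\Lambda_{ij}(s_0)=\Bigl\langle\frac{\nu_{0ij}}{\ell_i\ell_j}\Bigr\rangle.$$
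It does not depend on the normalization. Indeed $\partial1=0$, and $\partial(\ell_0/\ell_i)=(\partial\ell_0)/x_i$ has only terms of negative degree by Lemma~\ref{l:ct}.

Write $\equiv$ for equality of functions on $S_0$ outside a finite set.

\begin{prop}\label{p:Lambda}
(1) $\Lambda_{ij}$ depends only on the homotopy class of $\alpha_{ij}$ in $\Omega$, with ends on the two lines. We write it as $\Lambda_{ij}[\alpha_{ij}]$. Inserting a meridian of the line $s_0$ into the path adds the indicator function of $s_0$, up to sign.

(2) $\Lambda_{ij}[g\alpha]=g\Lambda_{ij}[\alpha]$ for $g\in G$.

(3) $\Lambda_{12}[\alpha_{12}]+\Lambda_{23}[\alpha_{23}]+\Lambda_{31}[\alpha_{31}]=0$ for every test family.

(4) There are functions $\tau_s:S_0\to\Q$, for $s\in S_1\cup S_2$, such that $g\tau_s\equiv\tau_{gs}$ for $g\in G$ and $\Lambda_{12}[\alpha_{12}]\equiv\tau_{s_1}-\tau_{s_2}$.
\end{prop}
\begin{pf}
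(1) Fix a normalization for the lines $s_0,s_i,s_j$. By Lemma~\ref{l:ct} and (\ref{e:values}), $\Lambda_{ij}(s_0)$ is $u_i^0-u_j^0$ plus a number that does not depend on the arcs. Changing the path changes $u_i^0-u_j^0$, up to sign, by the linking number of the resulting loop with the line $s_0$.

(2) Replacing $\wt O$ by $g\wt O$ is a change of marking. It turns a test family with path $\alpha$ into one with path $g\alpha$. It turns the invariant $\nu$ for the lines $s_l$ into that for the lines $gs_l$, with the translated normalization. Since $\partial$ is compatible with changes of marking, (2) follows.

(3) Divide (\ref{e:koszul}) by $\ell_1\ell_2\ell_3$ and apply $\partial$. As $\ell_0$ vanishes on the test family, the right side becomes $\partial\ell_0\cdot\nu_{123}/(x_1x_2x_3)$. By Lemma~\ref{l:ct} and (\ref{e:values}), taking constant terms gives
$$\Lambda_{12}(s_0)+\Lambda_{23}(s_0)+\Lambda_{31}(s_0)=\pm\tfrac12\langle\ell_0\rangle.$$
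Reverse the cyclic order of the fingers by a change near the small circle $O$. This reverses the sign. It changes neither the left side, by (1), nor $\langle\ell_0\rangle$, by Lemma~\ref{l:ct}. So both sides vanish.

(4) Let $s\in S_1\cup S_2$. Let $\kappa_{s,s_0}(y)$ be the algebraic number of crossings of the lines $s$ and $s_0$ during a generic equivariant homotopy from the reference lines to those of $y$. We fix its sign so that it equals the change of $u^0$ at the positive end of the line $s$. It is an invariant of degree $1$, it vanishes on test families, and $\kappa_{gs,gs_0}=\kappa_{s,s_0}$.

By Lemma~\ref{l:ct}, the number $\langle\kappa_{s,s_0}\rangle$ depends on the test family only through $(s_1,s_2)$. The same holds for $(s_2,s_3)$ and for $(s_3,s_1)$. So it does not depend on the test family at all.

The stabilizer $C_s$ of the line $s$ is infinite cyclic, is ordered by the direction of the line, and acts freely on $S_0$. During an equivariant homotopy, the crossings of the line $s$ with lines of $S_0$ form finitely many $C_s$-orbits. So for each $y$ the function $s_0\mapsto\kappa_{s,s_0}(y)$ is supported on finitely many orbits. By Lemma~\ref{l:ct}, so is $s_0\mapsto\langle\kappa_{s,s_0}\rangle$.

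Let $\delta_s$ be the indicator function of a subset of $S_0$ that meets each $C_s$-orbit in a negative half-line, and put
$$\tau_s(s_0)=\delta_s(s_0)\langle\kappa_{s,s_0}\rangle.$$
Two negative half-lines in one orbit differ by a finite set, so $g\tau_s\equiv\tau_{gs}$.

Now fix a test family. For each $s_0$ choose a normalization in which $u_1^0=u_2^0$ for this family. Put
$$h_{s_0}=\nu_{012}-\ell_1\ell_2\bigl(\delta_{s_1}(s_0)\kappa_{s_1,s_0}-\delta_{s_2}(s_0)\kappa_{s_2,s_0}\bigr)\in\Vt_3.$$
Then $h_{s_0}$ vanishes on the test family, and
$$\langle h_{s_0}/\ell_1\ell_2\rangle=(\Lambda_{12}-\tau_{s_1}+\tau_{s_2})(s_0).$$
By Lemma~\ref{l:ct} it suffices to show, for each marked link $y$, that $h_{s_0}(y)=0$ for almost all $s_0$.

Choose the equivariant homotopies for $y$, and a singular disc bounded by its circle $\wt O$. For $i=1,2$ choose a compact parameter interval $J_i$ of the line $s_i$ that contains its intersections with this disc and the end of the path $\alpha_{12}$. Let $B$ be a ball containing the disc, the path and the tracks of $J_1$ and $J_2$. For almost all $s_0$, the track of the line $s_0$ misses $B$.

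For such $s_0$, all meridians of $J_i$ with tails in $B$ have the same coordinate $u_i^0$. In the complement of the lines $s_0,s_1,s_2$, the circle $\wt O$ is a product of such meridians and their inverses. Hence $\nu_{012}(y)=\ell_1\ell_2(u_1^0-u_2^0)$. The difference $u_1^0-u_2^0$ is zero at the start of the homotopy. It changes only when the line $s_0$ crosses the line $s_i$ before $J_i$. The change is the contribution of that crossing to $\kappa_{s_1,s_0}-\kappa_{s_2,s_0}$. The crossings form finitely many $C_{s_i}$-orbits. So for almost all $s_0$, its crossings with the line $s_i$ all lie before $J_i$ if $\delta_{s_i}(s_0)=1$, and all lie after $J_i$ otherwise. This gives $h_{s_0}(y)=0$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{t:no}]
Suppose that a universal Vassiliev invariant exists, so that Proposition~\ref{p:Lambda} holds. Choose a point $p$ on a reference line $s\in S_1$. An element of $\pi_1(M_1\setminus K_0)$ is a homotopy class of paths $\beta$ in $\Omega$ from $p$ to some $gp$, $g\in G$. For a path $\alpha$ from $gp$ to a line of $S_2$, put
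$$\theta(\beta)=\Lambda_{12}[\beta\alpha]-\Lambda_{12}[\alpha].$$
Let $\omega$ be a path from a line of $S_3$ to $p$. Apply part (3) to the two tripods with $\alpha_{23}=(\omega\beta\alpha)^{-1}$ that branch at $p$ and at $gp$. This gives $\theta(\beta)=\Lambda_{31}[\omega\beta]-\Lambda_{31}[\omega]$, so $\theta(\beta)$ does not depend on $\alpha$. By part (2) it follows that
$$\theta(\beta\cdot g\beta')=\theta(\beta)+g\theta(\beta').$$
By part (4), the cocycle $\theta'(\beta)=\theta(\beta)-\tau_s+g\tau_s$ takes values in the module $\Q[S_0]$ of finitely supported functions. By part (1), its value on a meridian of $\wt K_0$ is, up to sign, the indicator function of that line.

Let $\widehat M$ be the covering of $M_1$ with fundamental group $\langle\gamma_0\rangle$. With coefficients in $\Q[S_0]$, consider the exact sequence
$$H^1(M_1\setminus K_0)\longrightarrow H^2(M_1,M_1\setminus K_0)\longrightarrow H^2(M_1).$$
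By Poincar\'e--Lefschetz duality, its second map is
$$H_1(K_0;\Q[S_0])\longrightarrow H_1(M_1,\partial M_1;\Q[S_0])=H_1(\widehat M,\partial\widehat M;\Q).$$
The image of $\theta'$ in the middle group is, up to sign, the closed curve $\wt K_0/\langle\gamma_0\rangle$. This curve generates $H_1(\widehat M;\Q)\cong\Q$, and by exactness it vanishes in $H_1(\widehat M,\partial\widehat M;\Q)$. Hence some loop in $\partial\widehat M$ represents a non-zero power of $\gamma_0$. This contradicts the choice of $\gamma_0$.
\end{pf}

\end{document}
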